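# Noise-tolerant self-testing and distillable entanglement from threshold games

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that rigidity survives parallel repetition with no dependence on the number of games. If two players win an expected fraction $\cos^2(\pi/8)-\varepsilon$ of $n$ parallel CHSH games, then local isometries extract $n$ qubit pairs whose average EPR fidelity is $1-O(\varepsilon)$. If they win at least a fraction $\cos^2(\pi/8)-\nu$ with probability $\kappa\ge e^{-\nu^4n}$, then for large $n$ their state has distillable entanglement at least $(1-O(\nu\log\frac1\nu))\kappa n$. Both error terms have the optimal order. The results extend to games with independent questions that robustly self-test a maximally entangled state. For these games at small constant noise, they strengthen the bound $\Omega(\kappa^2n)$ of Arnon-Friedman and Yuen on the entanglement of formation and answer three of their open questions.

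## 1 Introduction

A classical referee can learn a great deal about two quantum devices by playing a non-local game with them. For a *rigid* game such as CHSH, a near-optimal score determines the state and the measurements up to local isometries. Certifying many EPR pairs is harder, because a realistic device corrupts a constant fraction of its pairs. Its state is then almost orthogonal to the ideal one.

Arnon-Friedman and Yuen [AY] proposed *threshold games* for this setting. They showed that a state passing such a game with probability $\kappa$ has entanglement of formation at least $c_2\kappa^2n$. They asked whether the dependence on $\kappa$ can be improved, whether distillable entanglement can be certified, and whether the near-optimal strategies for the CHSH threshold game can be described. We approach all three through one question:

> *If two devices play $n$ games at once and score almost optimally on average, do they hold almost $n$ EPR pairs?*

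**What should a noise-tolerant self-test certify?** It cannot certify closeness to $n$ perfect pairs. We ask instead for one isometry per player that outputs $n$ registers, such that the $i$-th registers are nearly maximally entangled for an average $i$. The $n$ registers must be exact tensor factors. Testing each coordinate separately gives only $n$ *overlapping* qubits, and those can fit in dimension polynomial in $n$ [CRSV].

**Noise model.** Honest players may lose a small constant amount of winning probability in each game. Soundness assumes only that the devices are finite-dimensional and do not communicate. Every answer may depend on all of that player's questions.

### 1.1 Results and contributions

Let $\omega$ be the quantum value of a game $G$. In the threshold game $G^n_{\omega-\nu}$ the players receive $n$ independent instances at once and must win a fraction at least $\omega-\nu$ of them.

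A game is *free* if its two questions are independent. It is *$f$-rigid in dimension $d$* if, roughly, a score of $\omega-\varepsilon$ certifies the maximally entangled state $\Phi$ on $\mathbb C^d\otimes\mathbb C^d$ and the ideal measurements with error probability $f(\varepsilon)$ (Definition 4). CHSH is free and $f$-rigid with $d=2$ and $f(\varepsilon)=26\varepsilon$.

We write $E_F$ for the entanglement of formation, $E_D$ for the distillable entanglement, and $h$ for the binary entropy.

**Theorem 1 (Main theorem).** *Let $G$ be free and $f$-rigid in dimension $d$. There is a constant $K\ge 1$, independent of $n$ and $\nu$, such that the following holds whenever $\nu>0$ and $u:=Kf(\nu)\le\frac12$.*

***Completeness.*** *Independent repetition of a strategy of value at least $\omega-\nu/2$ wins $G^n_{\omega-\nu}$ with probability at least $1-e^{-\nu^2n/2}$.*

***Soundness.*** *Let $n\ge\nu^{-4}\ln(2/\nu)$. If a strategy using the state $\rho$ wins $G^n_{\omega-\nu}$ with probability $\kappa\ge e^{-\nu^4n}$, then*
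$$E_F(\rho)\ \ge\ E_D(\rho)\ \ge\ (1-\nu)\,\kappa\, n\,\big(\log d-h(u)-u\log(d^2-1)\big).$$

For CHSH this reads $E_D(\rho)\ge(1-O(\nu\log\frac1\nu))\kappa n$. By comparison, [AY] gives $E_F(\rho)\ge c_2\kappa^2n$ with $c_2<10^{-10}$ even at zero noise. The CHSH bound is tight in two respects.

1. *The leading term $\kappa n$ is optimal.* A mixture of $\Phi^{\otimes n}$, with weight $\kappa$, and a product state passes with probability at least $\kappa(1-e^{-2\nu^2n})$. It has $E_F\le\kappa n$.
2. *The order $\nu\log\frac1\nu$ is optimal.* Take $n$ EPR pairs, each phase-flipped with probability $\nu/2$. They pass by completeness. Their relative entropy with respect to the fully dephased, separable state is $(1-h(\nu/2))n$, and this bounds $E_D$ from above.

The same argument gives a self-testing theorem. The *infidelity* of a state $\tau$ of two qudits is $1-\operatorname{Tr}\tau\Phi$.

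**Theorem 2 (Noise-tolerant self-testing).** *Let $G$ be as above. There is a constant $K$ such that the following holds for every $n\ge1$. Suppose a strategy wins an expected fraction at least $\omega-\varepsilon$ of $n$ parallel instances. Then there are local isometries that output qudits $\mathsf Q_1,\dots,\mathsf Q_n$ for Alice and $\mathsf Q'_1,\dots,\mathsf Q'_n$ for Bob, together with junk, such that each of the following has average at most $Kf(\varepsilon)$ over $i\in[n]$:*

1. *the infidelity of $\mathsf Q_i\mathsf Q_i'$;*
2. *the probability that Alice's actual $i$-th answer differs from the outcome of the transpose of her ideal measurement for her $i$-th question, performed on $\mathsf Q'_i$;*
3. *the same probability with the players exchanged.*

A strategy that wins $G^n_{\omega-\nu}$ with probability $1-\delta$ satisfies the hypothesis with $\varepsilon=\nu+\delta$.

For CHSH the bound is $O(\varepsilon)$. This is optimal: mixing in a product state with weight $\varepsilon$ forces infidelity at least $\varepsilon/2$. A union bound also shows that the extracted state is within trace distance $O(\sqrt{n\varepsilon})$ of $\Phi^{\otimes n}$.

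These theorems are narrower than that of [AY] in two ways. They require a rigid game, and our constants are large, so the tolerated noise is independent of $n$ but very small. For arbitrary games and noise up to the classical limit, a linear dependence on $\kappa$ follows from a short combination of known results, which we record.

**Proposition 3.** *Let $G$ be any two-player game, and let $\omega-\nu$ exceed its classical value. There is $c>0$ such that, for large $n$, any state winning $G^n_{\omega-\nu}$ with probability $\kappa\ge2^{-cn/3}$ has $E_F\ge c\kappa n/2$ and squashed entanglement at least $c\kappa n/4$.*

### 1.2 Why distillable entanglement?

The entanglement of formation concerns the resources needed to make a state. The distillable entanglement counts the EPR pairs that can be recovered from it. It can vanish when $E_F$ is positive, and even when the state yields a secret key [HHHO]. Some Bell inequalities are violated by undistillable states [VB], so Theorem 1 needs some restriction on the game or the noise.

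### 1.3 Proof technique

Single-game rigidity places a virtual qudit in Bob's system for each coordinate. We want an extension of Bob's state in which $n$ genuine qudits are maximally entangled with these virtual ones. Alice can reach any such extension from a purification. We choose the extension with the least total infidelity and show that it could be improved unless that infidelity is already small.

The improvement uses a *blurred record* of Alice's questions and answers, with half of the coordinates erased and the remaining answers randomized. Since Bob can predict Alice's answers, the record reveals little about the erased questions. This implies that one global instrument acts on each virtual qudit almost as an ideal weak measurement, while preserving Bob's state exactly.

We apply this instrument coherently and try to undo it on the genuine qudits. A perfect pair is restored, and an imperfect pair is repaired with constant probability. Each step thus shrinks the old error by a constant factor and adds an error of order $f(\varepsilon)$, so errors do not accumulate with $n$.

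Several ingredients are borrowed. The chain-rule bound and the conditioning on a small sample come from parallel repetition [Raz, Rao, JPY], as in [AY]. The repair step is in the spirit of dissipative state preparation [VWC].

### 1.4 Related work

The parallel self-tests for CHSH and the magic square game in [McK, Col, CN] have error $\mathrm{poly}(n)\,\varepsilon^{\Omega(1)}$, for instance $O(n^{3/2}\sqrt\varepsilon)$ in [Col]. The test of Natarajan and Vidick [NV] has error independent of $n$, but it certifies global fidelity and therefore rejects independently noisy pairs. Average fidelity has been used for verification when separate copies are given [GSD], and it is related to the Wasserstein distance of [DMTL].

The closest noise-tolerant results are sequential. Arnon-Friedman and Bancal [AB] certify distillable entanglement when subsystems are produced and tested one at a time. Arqand, Kundu and Tan [AKT] recently proved Rényi-divergence rigidity theorems at constant noise for sequential devices, and they note that existing parallel self-tests fail in that regime.

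In the parallel setting, device-independent key distribution is known at small constant rates [JMS, MD]. Recent threshold theorems bound the value of repeated games for entangled players [OAI] and for players with noisy EPR pairs [KL]. These works do not extract entanglement. We know of no earlier parallel self-test at constant noise, and of no linear lower bound on $E_D$ from a threshold game at constant noise.

### 1.5 Future work

1. Reduce the constants. For CHSH, our value of $K_0$ in Proposition 6 exceeds $10^7$.
2. Decide whether every CHSH threshold above $3/4$ certifies $E_D=\Omega(n)$.
3. Extend Theorem 2 to correlated questions and partially entangled states.

## 2 Preliminaries

All spaces are finite-dimensional. Entanglement measures, $h$ and $\log$ use base 2. The entropy $H$, mutual information $I$ and relative entropy $D$ use natural logarithms. Boldface denotes $n$-tuples, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. See [Wil] for standard facts.

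### 2.1 Quantum information theory

By Lieb's theorem [Lie], $\operatorname{Tr}\alpha^{1/2}\beta^{1/2}$ is jointly concave in positive operators. It is also homogeneous, so
$$\Big\|\big(\textstyle\sum_j\alpha_j\big)^{1/2}-\big(\sum_j\beta_j\big)^{1/2}\Big\|_2^2\le\sum_j\|\alpha_j^{1/2}-\beta_j^{1/2}\|_2^2. \tag{1}$$
For states, $D(\alpha\|\beta)\ge-2\ln\operatorname{Tr}\alpha^{1/2}\beta^{1/2}$, and hence
$$\|\alpha^{1/2}-\beta^{1/2}\|_2^2\le D(\alpha\|\beta). \tag{2}$$

Given a reference distribution $\mu$ and a state $\sigma$ that is classical on $\mathbf X$, define
$$\operatorname{lk}(\mathbf X|\mathsf S)=D(\sigma_{\mathbf X\mathsf S}\|\mu^n\otimes\sigma_{\mathsf S})=-H(\mathbf X|\mathsf S)-\mathbb E\ln\mu^n(\mathbf X)\ \ge 0.$$
Subadditivity and the chain rule for conditional entropy give, for $T\subseteq[n]$,
$$\textstyle\sum_i\operatorname{lk}(X_i|\mathsf S)\le\operatorname{lk}(\mathbf X|\mathsf S),\qquad \operatorname{lk}(\mathbf X_{T^c}|\mathbf X_T\mathsf S)\le\operatorname{lk}(\mathbf X|\mathsf S), \tag{3}$$
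$$\operatorname{lk}(\mathbf X|\mathsf S\mathsf S')=\operatorname{lk}(\mathbf X|\mathsf S)+I(\mathbf X:\mathsf S'|\mathsf S). \tag{4}$$

A *virtual qudit* in $\mathsf R$ is a map $\pi(O)=U^*(O\otimes1)U$, where $U:\mathsf R\to\mathbb C^d\otimes\mathbb C^m$ is unitary. We write $\Phi_{\mathsf Q\pi}=(\mathrm{id}\otimes\pi)(\Phi)$, and similarly for two virtual qudits in different systems. For any vector $v$,
$$\|(O\otimes1-1\otimes O^{\mathsf T})v\|\le2\|(1-\Phi)v\|\quad\text{if }\|O\|\le1, \tag{5}$$
$$\mathbb E_O\|(O\otimes1-1\otimes O^{\mathsf T})v\|^2=2\|(1-\Phi)v\|^2. \tag{6}$$
In (6), $O$ is a uniformly random Weyl operator, so that $\mathbb E_O\,O\otimes\bar O=\Phi$.

### 2.2 Entanglement measures

$E_D(\rho)$ is the optimal asymptotic rate at which copies of $\rho$ yield EPR pairs under two-way LOCC. The relative entropy of entanglement $E_R$ satisfies $E_D\le E_R\le E_F$ [HHHH]. The hashing inequality [DW] states that $E_D(\tau_{\mathsf{AB}})\ge(H(\mathsf B)_\tau-H(\mathsf{AB})_\tau)/\ln2$.

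### 2.3 Two-player games

A free game has questions $(x,y)\sim\mu_A\times\mu_B$, with full support on $\mathcal X\times\mathcal Y$, and answers in $\mathcal A\times\mathcal B$. Strategies may use mixed states and POVMs. A family of projective measurements is *irreducible* if only scalars commute with all of its elements.

**Definition 4.** Let $d\ge2$, and let $f:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with $f(0)=0$ and $f(\varepsilon)\ge\varepsilon$. A free game is *$f$-rigid in dimension $d$* if there are irreducible families of projective measurements $\{P^x_a\}$ and $\{\Pi^y_b\}$ on $\mathbb C^d$ with the following property. Every strategy of value $\omega-\varepsilon$ admits local isometries, which output qudits $\mathsf Q$ for Alice and $\mathsf Q'$ for Bob together with junk, such that each of the following is at most $f(\varepsilon)$:

- (R1) the infidelity of $\mathsf{QQ}'$;
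- (R2) the probability, over $x\sim\mu_A$, that Alice's actual answer differs from the outcome of $\{(P_a^x)^{\mathsf T}\}_a$ on $\mathsf Q'$;
- (R3) the probability, over $y\sim\mu_B$, that Bob's actual answer differs from the outcome of $\{(\Pi_b^y)^{\mathsf T}\}_b$ on $\mathsf Q$.

This is an operational form of robust self-testing. The appendix verifies it for CHSH. Concavity gives $f(\lambda\varepsilon)\le\lambda f(\varepsilon)$ for $\lambda\ge1$. Below, $O(\cdot)$ hides constants that depend only on the game and its ideal measurements.

## 3 Proof of Theorem 1

We prove a statement in which the players generate their own questions, possibly with some leakage. An *experiment* consists of a pure state $\psi$ on $\mathsf{ABE}$, a POVM on $\mathsf A$ with outcome $(\mathbf X,\mathbf A)$, and a POVM on $\mathsf B$ with outcome $(\mathbf Y,\mathbf B)$. Its *score* $w$ is the expected fraction of winning coordinates. Its *leakage* is
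$$\eta=\tfrac1n\big(\operatorname{lk}(\mathbf X|\mathsf{BE})+\operatorname{lk}(\mathbf Y|\mathsf{AE})\big).$$
The two terms use the references $\mu_A$ and $\mu_B$, and in each term only the named player has measured.

**Theorem 5.** *Let $G$ be free and $f$-rigid. For any experiment, $t:=\omega-w+\sqrt{2\eta}$ is nonnegative, and there are isometries on $\mathsf A$ and on $\mathsf B$ that output $n$ pairs of qudits with average infidelity $O(f(t)+\sqrt\eta)$.*

**Proof of Theorem 1 from Theorem 5.** Completeness is Hoeffding's inequality. For soundness, purify $\rho$ and let $A_{\mathbf x}(\mathbf a)$ be Alice's POVM elements. Note that $\nu\le u\le\frac12$. Consider the following LOCC protocol.

1. Alice applies the isometry $\sum_{\mathbf x,\mathbf a}\sqrt{\mu_A^n(\mathbf x)}\,|\mathbf x,\mathbf a\rangle\otimes A_{\mathbf x}(\mathbf a)^{1/2}$, and Bob applies its analogue.
2. They choose a list $S$ of $s=\lceil\nu^2n\rceil$ independent uniform indices. They measure the questions and answers at those indices only, and exchange the outcomes $r$.
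3. They accept if a fraction at least $\omega-2\nu$ of the listed games is won.

Given $(S,r)$, the remaining state is pure. Together with the measurements of all question and answer registers, it forms an experiment. Let $\bar w$ and $\bar\eta$ be the mean score and mean leakage conditioned on acceptance, and let $p$ be the acceptance probability.

*Score.* The measurements commute, so the full transcript is distributed as in the game and is independent of $S$. Given the transcript, the sampled winning fraction deviates from the true one by $\nu$ in a given direction with probability at most $q=e^{-2\nu^4n}$. The hypotheses give $e^{-\nu^4n}\le\nu/2$. Therefore
$$p\ge(1-q)\kappa\ge(1-\nu)\kappa,\qquad q/p\le2e^{-\nu^4n}\le\nu.$$
Conditioned on acceptance, the true fraction is below $\omega-3\nu$ with probability at most $q/p$. Hence $\bar w\ge\omega-4\nu$.

*Leakage.* Fix $S$, and let $\sigma^r$ be the state of $\mathbf X\mathsf{BE}$ given $r$. By no-signalling, $\sum_r\Pr(r|S)\sigma^r=\mu_A^n\otimes\vartheta$ for some state $\vartheta$. So $\sigma^r\le\mu_A^n\otimes\vartheta/\Pr(r|S)$, and
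$$\operatorname{lk}(\mathbf X|\mathsf{BE})_{\sigma^r}\le D(\sigma^r\|\mu_A^n\otimes\vartheta)\le\ln\frac1{\Pr(r|S)}.$$
The same holds for Bob. With $m=|\mathcal X||\mathcal Y||\mathcal A||\mathcal B|$, the conditional mean of $1/\Pr(r|S)$ is at most $m^s/p$. Jensen's inequality then gives
$$\bar\eta\le\tfrac2n\big(s\ln m+\ln\tfrac1p\big)\le4\nu^2\ln m+4\nu^4.$$

*Distillation.* On acceptance, the players apply the isometries of Theorem 5 for $(S,r)$. By concavity, the mean infidelity of their $n$ pairs is
$$O\big(f(4\nu+\sqrt{2\bar\eta})+\sqrt{\bar\eta}\big)=O(f(\nu)),$$
which is at most $u$ for a suitable $K$.

They next apply $O\otimes\bar O$ to each pair, with independent random Weyl operators $O$. This preserves the infidelities and makes Bob's marginal maximally mixed. A pair with infidelity $v$ has entropy at most $h(v)+v\log(d^2-1)$ bits, and this function is concave and increasing on $[0,\frac12]$. By subadditivity and hashing, the output has
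$$E_D\ge n\big(\log d-h(u)-u\log(d^2-1)\big).$$
Running the protocol on many copies of $\rho$ and distilling the accepted outputs achieves $p$ times this rate. ∎

The core of Theorem 5 is a statement about one player. Fix an irreducible family $\{P^x_a\}$ on $\mathbb C^d$ with $k=|\mathcal A|$ outcomes, and a distribution $\mu$ of full support on $\mathcal X$.

**Proposition 6 (Extraction).** *There is a constant $K_0$, depending only on $\mu$ and $\{P^x_a\}$, with the following property. Let $\sigma=\sum_{\mathbf x,\mathbf a}|\mathbf x,\mathbf a\rangle\langle\mathbf x,\mathbf a|\otimes\sigma_{\mathbf x,\mathbf a}$ be a state on $\mathbf{XA}\mathsf R$ with marginal $\rho$ on $\mathsf R$. Let $\pi_1,\dots,\pi_n$ be arbitrary virtual qudits in $\mathsf R$. Put*
$$e_i=\sum_{\mathbf x,\mathbf a}\operatorname{Tr}\big[\sigma_{\mathbf x,\mathbf a}\,\pi_i(1-P^{x_i}_{a_i})\big],\qquad e=\frac1n\sum_ie_i,\qquad\eta=\frac1n\operatorname{lk}(\mathbf X|\mathsf R).$$
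*Then there is a state $\tau$ on $\mathsf Q_1\cdots\mathsf Q_n\mathsf R$ with $\tau_{\mathsf R}=\rho$ and*
$$\frac1n\sum_i\operatorname{Tr}\big[\tau(1-\Phi_{\mathsf Q_i\pi_i})\big]\le K_0(e+\eta).$$

We need some notation before stating the lemmas behind it. Let $\mathcal P_x(Y)=\sum_aP^x_aYP^x_a$, which is an orthogonal projection in the Hilbert–Schmidt inner product. By irreducibility there is $g\in(0,1]$ such that, for all $d\times d$ matrices $Y$,
$$\sum_x\mu(x)\|Y-\mathcal P_xY\|_2^2\ge g\,\big\|Y-\tfrac{\operatorname{Tr}Y}d\,1\big\|_2^2. \tag{7}$$

**The blurred record.** Independently for each $j$, let $A'_j$ equal $A_j$ with probability $\frac12$ and be uniform in $\mathcal A$ otherwise. Then, with fresh randomness, set $C_j=(X_j,A'_j)$ with probability $\frac12$ and $C_j=\bot$ otherwise. Write $N(c|x,a)$ for this channel, and let
$$\sigma_{\mathbf c}=\sum_{\mathbf x,\mathbf a}\prod_jN(c_j|x_j,a_j)\,\sigma_{\mathbf x,\mathbf a},\qquad\text{so that}\quad\sum_{\mathbf c}\sigma_{\mathbf c}=\rho.$$
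The corresponding ideal POVM on one qudit is $M_c=\sum_{x,a}\mu(x)N(c|x,a)P^x_a$. Explicitly,
$$M_\bot=\tfrac12,\qquad M_{(x,a)}=\tfrac{\mu(x)}4\big(P^x_a+\tfrac1k\big).$$

**Lemma 7 (The record hides each question).** *Let $\ell_i=\operatorname{lk}(X_i|\mathbf C_{-i}\mathsf R)$. Then $\frac1n\sum_i\ell_i\le2\eta+\frac12e\ln(k+1)$.*

**Lemma 8 (The record factorizes).** *For each $i$ there are positive operators $L_{\mathbf c_{-i}}$ on $\mathsf R$, commuting with the image of $\pi_i$, such that*
$$\sum_{\mathbf c}\big\|\sigma_{\mathbf c}^{1/2}-\pi_i(M_{c_i}^{1/2})L_{\mathbf c_{-i}}\big\|_2^2\le\delta_i^2,\qquad\delta_i:=\frac3{\sqrt g}\big(\sqrt{2e_i}+\sqrt{\ell_i}\big).$$

**Lemma 9 (The ideal measurement repairs a pair).** *Consider qudits $\mathsf Q$ and $\mathsf R_0$, and let $W=\sum_c|c\rangle_{\mathsf C}\otimes M_c^{1/2}$ act on $\mathsf R_0$. There is a channel $\mathcal D$ from $\mathsf{CQ}$ to $\mathsf Q$ such that*
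$$W^*\,\mathcal D^*(1-\Phi_{\mathsf{QR}_0})\,W\le(1-\gamma)(1-\Phi_{\mathsf{QR}_0}),\qquad\gamma=\frac g{16d^2}.$$

The lemmas are proved in Section 3.1.

**Proof of Proposition 6.** Write $h_i=1-\Phi_{\mathsf Q_i\pi_i}$. The states with marginal $\rho$ on $\mathsf R$ form a compact set. Choose $\tau$ in this set to minimize $\mathcal E=\frac1n\sum_i\operatorname{Tr}\tau h_i$.

Purify $\tau$ with a large enough system $\mathsf F$. By the Schmidt decomposition, the purification is $\rho^{1/2}|\Gamma\rangle$. Here $|\Gamma\rangle=\sum_j|j\rangle_{\mathsf R}|\varphi_j\rangle$, where $\{|j\rangle\}$ is an eigenbasis of $\rho$ and the $\varphi_j$ are orthonormal in $\mathsf Q_1\cdots\mathsf Q_n\mathsf F$. For any operator $Y$ on $\mathsf R$, the vector $Y|\Gamma\rangle$ has norm $\|Y\|_2$ and marginal $YY^*$ on $\mathsf R$. Hence
$$\chi=\sum_{\mathbf c}|\mathbf c\rangle\otimes\sigma_{\mathbf c}^{1/2}|\Gamma\rangle$$
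is a unit vector with marginal $\rho$ on $\mathsf R$.

Apply $\mathcal D$ to every $\mathsf C_i\mathsf Q_i$ and discard $\mathsf F$. The resulting state $\tau'$ still has marginal $\rho$. Moreover $\operatorname{Tr}\tau'h_i=\|H_i^{1/2}\chi\|^2$, where $H_i=\mathcal D^*(h_i)$ satisfies $0\le H_i\le1$.

Fix $i$ and define
$$\zeta=\sum_{\mathbf c_{-i}}|\mathbf c_{-i}\rangle\otimes L_{\mathbf c_{-i}}|\Gamma\rangle,\qquad W_i=\sum_c|c\rangle_{\mathsf C_i}\otimes\pi_i(M_c^{1/2}).$$
Lemma 8 says that $\|\chi-W_i\zeta\|\le\delta_i$. Lemma 9, applied to the virtual qudit $\pi_i$, then gives
$$\|H_i^{1/2}\chi\|\le\sqrt{1-\gamma}\,\|h_i\zeta\|+\delta_i.$$

Let $\Lambda=(\sum_{\mathbf c_{-i}}L_{\mathbf c_{-i}}^2)^{1/2}$. Each $L_{\mathbf c_{-i}}$ commutes with $h_i$, and so does $\Lambda$. Therefore
$$\|h_i\zeta\|^2=\langle\Gamma|\Lambda^2h_i|\Gamma\rangle=\|h_i\Lambda|\Gamma\rangle\|^2.$$
Since $\sum_{\mathbf c}\pi_i(M_{c_i})L^2_{\mathbf c_{-i}}=\Lambda^2$, Lemma 8 and (1) give $\|\rho^{1/2}-\Lambda\|_2\le\delta_i$. Thus $\|h_i\zeta\|\le\sqrt{\operatorname{Tr}\tau h_i}+\delta_i$, and
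$$\sqrt{\operatorname{Tr}\tau'h_i}\le\sqrt{1-\gamma}\,\sqrt{\operatorname{Tr}\tau h_i}+2\delta_i.$$

Take the root mean square over $i$, and put $\delta^2=\frac1n\sum_i\delta_i^2$. Minimality of $\tau$ gives $\sqrt{\mathcal E}\le\sqrt{1-\gamma}\sqrt{\mathcal E}+2\delta$, so $\mathcal E\le16\delta^2/\gamma^2$. Finally, Lemma 7 gives
$$\delta^2\le\frac{18}g\Big(2e+2\eta+\frac12e\ln(k+1)\Big).$$
The proposition follows with $K_0=288\,(2+\frac12\ln(k+1))/(g\gamma^2)$. ∎

To apply single-game rigidity to an experiment, we must first remove the leakage from one coordinate.

**Lemma 10.** *Let $\psi_{\mathsf{AR}}$ be pure. Suppose a POVM on $\mathsf A$ with outcome $(X,A)$ has $\operatorname{lk}(X|\mathsf R)=\lambda$. Then there are POVMs $\tilde A_x$ on $\mathsf A$ such that drawing $x\sim\mu$ and measuring $\tilde A_x$ gives a state of $XA\mathsf R$ within trace distance $\sqrt\lambda$ of the original one.*

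**Proof of Theorem 5.** We may assume $\eta\le1$ for the infidelity bound, since it is otherwise trivial.

*Virtual qudits.* Let $w_i$ be the winning probability at coordinate $i$. Put $\lambda_i=\operatorname{lk}(X_i|\mathsf{BE})$ and $\lambda_i'=\operatorname{lk}(Y_i|\mathsf{AE})$. By (3), $\sum_i(\lambda_i+\lambda_i')\le\eta n$.

Apply Lemma 10 to the $i$-th marginal of Alice's POVM, and then to Bob's. Since the game is free, this gives a strategy for $G$ on the same state $\psi$. Its value $\omega-\varepsilon_i$ satisfies
$$0\le\varepsilon_i\le\omega-w_i+\sqrt{\lambda_i}+\sqrt{\lambda'_i}.$$
Cauchy–Schwarz gives $0\le\frac1n\sum_i\varepsilon_i\le t$, and so $\frac1n\sum_if(\varepsilon_i)\le f(t)$.

Take the isometries of Definition 4 for each $i$ and pad their junk spaces to a common dimension. Enlarge $\mathsf A$ and $\mathsf B$ so that all these isometries extend to unitaries, and extend the POVMs arbitrarily. This defines virtual qudits $\pi_i$ in $\mathsf A$ and $\pi'_i$ in $\mathsf B$. By (R1),
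$$\beta_i:=\|(1-\Phi_{\pi_i\pi'_i})\psi\|\le\sqrt{f(\varepsilon_i)}.$$
By (R2) and Lemma 10, measuring $(P^{X_i})^{\mathsf T}$ on $\pi'_i$ predicts the original answer $A_i$ with error probability $e_i\le f(\varepsilon_i)+\sqrt{\lambda_i}$.

*Extraction.* Apply Proposition 6 with $\mathsf R=\mathsf{BE}$, the virtual qudits $\pi_i'$ and the transposed measurements. The resulting $\tau$ extends $\psi_{\mathsf{BE}}$. Purifications differ by an isometry, so some isometry $U_A$ from $\mathsf A$ to $\mathsf Q_1\cdots\mathsf Q_n$ and junk produces $\tau$ from $\psi$. Put
$$\alpha_i=\|(1-\Phi_{\mathsf Q_i\pi'_i})U_A\psi\|.$$
Exchanging the players gives $U_B$ and $\alpha'_i=\|(1-\Phi_{\pi_i\mathsf Q_i'})U_B\psi\|$. The averages of $\alpha_i^2$ and $\alpha_i'^2$ are $O(f(t)+\sqrt\eta)$.

*Matching the two sides.* Let $U=U_A\otimes U_B$ and $\|O\|\le1$. Three applications of (5) give
$$O_{\mathsf Q_i}U\psi\ \approx_{2\alpha_i}\ U\pi'_i(O^{\mathsf T})\psi\ \approx_{2\beta_i}\ U\pi_i(O)\psi\ \approx_{2\alpha_i'}\ O^{\mathsf T}_{\mathsf Q_i'}U\psi, \tag{8}$$
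where each subscript bounds the Euclidean distance. Put $\xi_i=2(\alpha_i+\beta_i+\alpha_i')$. By (6), the infidelity of $\mathsf Q_i\mathsf Q_i'$ is at most $\xi_i^2/2$. Its average is therefore $O(f(t)+\sqrt\eta)$. ∎

### 3.1 Proofs of the lemmas

#### Proof of Lemma 7

*Intuition.* Answers that $\mathsf R$ can already predict carry little information about other questions. The added noise makes the cost of a wrong prediction a constant, which avoids a factor $\ln(1/e)$.

Fix the set $T$ of unerased coordinates. By (3) and (4),
$$\sum_{i\notin T}\operatorname{lk}(X_i|\mathbf X_T\mathbf A'_T\mathsf R)\le\operatorname{lk}(\mathbf X_{T^c}|\mathbf X_T\mathbf A'_T\mathsf R)\le\eta n+I(\mathbf X_{T^c}:\mathbf A'_T|\mathbf X_T\mathsf R).$$

Let $N_0(\cdot|a)$ be the law of $A'_j$ given $A_j=a$. Its entropy $H_0$ does not depend on $a$. For $a\ne\hat a$, a direct calculation gives $D(N_0(\cdot|a)\|N_0(\cdot|\hat a))=\frac12\ln(k+1)$.

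Let $\hat A_j$ be the outcome of measuring $\pi_j(P^{X_j})$, so that $\Pr[\hat A_j\ne A_j]=e_j$. Data processing and the cross-entropy bound give
$$H(A'_j|X_j\mathsf R)\le H(A_j'|\hat A_j)\le\mathbb E\big[-\ln N_0(A'_j|\hat A_j)\big]=H_0+\tfrac12e_j\ln(k+1).$$
On the other hand, $H(\mathbf A'_T|\mathbf X\mathsf R)\ge H(\mathbf A_T'|\mathbf{XA}\mathsf R)=|T|H_0$. By subadditivity,
$$I(\mathbf X_{T^c}:\mathbf A'_T|\mathbf X_T\mathsf R)=H(\mathbf A'_T|\mathbf X_T\mathsf R)-H(\mathbf A'_T|\mathbf X\mathsf R)\le\tfrac12\ln(k+1)\sum_{j\in T}e_j.$$

Now average over the uniformly random set $T$. Each $i$ is erased with probability $\frac12$, independently of everything else, and the rest of the erasure pattern is part of $\mathbf C_{-i}$. Hence $\frac12\sum_i\ell_i\le\eta n+\frac14en\ln(k+1)$. ∎

#### Proof of Lemma 8

*Intuition.* Given the question $x$, the state nearly commutes with $P^x$. It also barely depends on $x$. So it nearly commutes with the whole virtual qudit.

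Write $P^x_a$ for $\pi_i(P^x_a)$. Let $\theta_{x,a}$ be the unnormalized state of $\mathbf C_{-i}\mathsf R$ on the event $(X_i,A_i)=(x,a)$. Put $\theta_x=\sum_a\theta_{x,a}$ and $\theta=\sum_x\theta_x$. Every operator below is block diagonal in $\mathbf c_{-i}$. Define
$$\Theta_{x,a}=P^x_a\,\theta_{x,a}^{1/2}P^x_a,\qquad\Theta_x=\sum_a\Theta_{x,a},\qquad b=\sqrt{2e_i}+\sqrt{\ell_i}.$$

For a Hermitian $Y$ and a projection $P$, the decomposition $Y-PYP=(1-P)Y+PY(1-P)$ is orthogonal. Each term has norm at most $\|(1-P)Y\|_2$. Therefore
$$\sum_{x,a}\|\theta_{x,a}^{1/2}-\Theta_{x,a}\|_2^2\le2e_i. \tag{9}$$

For fixed $x$, the $\Theta_{x,a}$ are positive with orthogonal supports, so $\Theta_x=(\sum_a\Theta_{x,a}^2)^{1/2}$. Then (1) and (9) give $\sum_x\|\theta_x^{1/2}-\Theta_x\|_2^2\le2e_i$. By (2), $\sum_x\|\theta_x^{1/2}-\sqrt{\mu(x)}\,\theta^{1/2}\|_2^2\le\ell_i$. Together,
$$\sum_x\|\Theta_x-\sqrt{\mu(x)}\,\theta^{1/2}\|_2^2\le b^2. \tag{10}$$
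Since $\mathcal P_x$ is an orthogonal projection that fixes $\Theta_x$, it follows that
$$\sum_x\mu(x)\|\theta^{1/2}-\mathcal P_x\theta^{1/2}\|_2^2\le b^2.$$

Let $L=\mathbb E_O\,\pi_i(O)\theta^{1/2}\pi_i(O)^*$, averaged over Weyl operators. This operator is positive and commutes with the image of $\pi_i$. Inequality (7) compares two quadratic forms, so it remains true after tensoring with the identity map. It gives $\|\theta^{1/2}-L\|_2\le b/\sqrt g$.

Using $\Theta_{x,a}=P^x_a\Theta_x$ and (10), we obtain
$$\sum_{x,a}\|\Theta_{x,a}-\sqrt{\mu(x)}P^x_aL\|_2^2=\sum_x\|\Theta_x-\sqrt{\mu(x)}L\|_2^2\le(1+g^{-1/2})^2b^2.$$
Combining this with (9) and $g\le 1$ gives
$$\sum_{x,a}\|\theta_{x,a}^{1/2}-\sqrt{\mu(x)}P^x_aL\|_2^2\le(2+g^{-1/2})^2b^2\le\delta_i^2.$$

For each $c$, apply (1) to the operators $N(c|x,a)\theta_{x,a}$ and $N(c|x,a)\mu(x)P_a^xL^2$, summed over $(x,a)$. The first sum has blocks $\sigma_{\mathbf c}$ with $c_i=c$. The second sum is $\pi_i(M_c)L^2$, whose square root is $\pi_i(M_c^{1/2})L$. Summing over $c$ proves the lemma, with $L_{\mathbf c_{-i}}$ the blocks of $L$. ∎

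#### Proof of Lemma 9

Let $J=\sum_c|c\rangle\otimes\overline{M_c^{1/2}}$, an isometry from $\mathsf Q$ to $\mathsf{CQ}$. Define
$$\mathcal D(\vartheta)=J^*\vartheta J+\operatorname{Tr}[(1-JJ^*)\vartheta]\,\tfrac1d\,1.$$
Then $\mathcal D^*(\Phi)=J\Phi J^*+(1-JJ^*)/d^2$.

Put $\Sigma=J^*W=\sum_c\overline{M_c^{1/2}}\otimes M_c^{1/2}$. This operator satisfies $0\le\Sigma\le1$ and fixes $|\Phi\rangle$. Hence
$$W^*\mathcal D^*(\Phi)W=\Phi+(1-\Sigma^2)/d^2.$$
Since $1-\Sigma^2\ge1-\Sigma$, it suffices to show that $1-\Sigma\ge\frac g{16}(1-\Phi)$.

Identify $(1\otimes Y)|\Phi\rangle$ with the matrix $Y$. Then $\Sigma$ acts as $Y\mapsto\sum_cM_c^{1/2}YM_c^{1/2}$. We have
$$M_{(x,a)}^{1/2}=\tfrac12\sqrt{\mu(x)}\,(k^{-1/2}+zP^x_a),\qquad z^2=\frac{\sqrt{k+1}-1}{\sqrt{k+1}+1}\ge\frac14,$$
where the last inequality uses $k\ge2$. Therefore
$$\langle Y,(1-\Sigma)Y\rangle=\frac12\sum_c\|[M_c^{1/2},Y]\|_2^2=\frac{z^2}4\sum_x\mu(x)\|Y-\mathcal P_xY\|_2^2.$$
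Inequality (7) finishes the proof. ∎

#### Proof of Lemma 10

Let $\theta_{x,a}$ be the unnormalized conditional states of $\mathsf R$, and let $\theta_x=\sum_a\theta_{x,a}$. Choose POVMs $E_x$ with $\theta_{x,a}=\theta_x^{1/2}E_x(a)\theta_x^{1/2}$.

The operators $\psi_{\mathsf R}^{1/2}E_x(a)\psi_{\mathsf R}^{1/2}$ are positive and sum over $a$ to $\psi_{\mathsf R}$. So they are the conditional states produced by some POVM $\tilde A_x$ on $\mathsf A$ [HJW].

Let $|\Omega\rangle=\sum_j|j\rangle|j\rangle$ on two copies of $\mathsf R$. By (2), the unit vectors
$$\sum_x|x\rangle\otimes(\theta_x^{1/2}\otimes1)|\Omega\rangle\quad\text{and}\quad\sum_x\sqrt{\mu(x)}\,|x\rangle\otimes(\psi_{\mathsf R}^{1/2}\otimes1)|\Omega\rangle$$
are within Euclidean distance $\sqrt\lambda$, and hence within trace distance $\sqrt\lambda$. Measuring $x$, and then $E_x^{\mathsf T}$ on the second copy, turns them into the two states in the lemma. ∎

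### 3.2 Proof of Theorem 2

Purify the state and use the POVM $\mu_A^n(\mathbf x)A_{\mathbf x}(\mathbf a)$ for Alice and its analogue for Bob. This is an experiment with $\eta=0$ and $t\le\varepsilon$. Theorem 5 gives item 1.

For item 2, keep the notation from the proof of Theorem 5. Let $A^i_x(a)$ be Alice's POVM for her $i$-th answer, averaged over her other questions. The probability in question is
$$\sum_{x,a}\mu_A(x)\,\big\|A^i_x(a)^{1/2}\,(1-P^x_a)^{\mathsf T}_{\mathsf Q'_i}\,U_B\psi\big\|^2.$$
By the last two steps of (8), the vector $(1-P^x_a)^{\mathsf T}_{\mathsf Q_i'}U_B\psi$ is within $\xi_i$ of $U_B\,\pi'_i((1-P^x_a)^{\mathsf T})\psi$. With the latter vector in its place, the sum equals $e_i$. The probability is therefore at most $2e_i+2|\mathcal A|\xi_i^2$, which has average $O(f(\varepsilon))$. Item 3 is symmetric. ∎

## Appendix: Omitted proofs

**CHSH is $f$-rigid with $f(\varepsilon)=26\varepsilon$.** This is the standard argument (compare [RUV]), included to fix the form we use. Alice's ideal observables are the Paulis $Z$ and $X$, and Bob's are $(Z\pm X)/\sqrt2$.

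Purify the state to $\psi$. After local Naimark dilations, the players' observables $A_x$ and $B_y$ are reflections. By Jordan's lemma, after padding one-dimensional blocks, Bob's space contains a qubit with Paulis $Z_B,X_B$ such that
$$B_y=Z_B\cos\phi+(-1)^yX_B\sin\phi.$$
Here $\phi$ acts on the other tensor factor and has spectrum in $[0,\pi/2]$.

Put $\hat Z=(B_0+B_1)/\sqrt2$ and $\hat X=(B_0-B_1)/\sqrt2$. Expanding the squares for a strategy of value $\omega-\varepsilon$ gives
$$\|(A_0-\hat Z)\psi\|^2+\|(A_1-\hat X)\psi\|^2=8\sqrt2\,\varepsilon=:b^2.$$
For signs $a,z$ and $c\ge0$ we have $|z-cz|\le|a-cz|$. Applying this in joint eigenbases yields
$$\|(Z_B-\hat Z)\psi\|^2+\|(X_B-\hat X)\psi\|^2\le b^2,$$
$$\|(A_0-Z_B)\psi\|^2+\|(A_1-X_B)\psi\|^2\le4b^2.$$
Two commuting reflections $F,F'$ give different outcomes with probability $\frac14\|(F-F')\psi\|^2$. So the error in (R2) is at most $b^2/2$.

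Symmetrically, Alice has a qubit with Paulis $Z',X'$ such that $\|(B_0-Z')\psi\|^2+\|(B_1-X')\psi\|^2\le4b^2$. Choose its basis so that its Paulis are $Z_A=(Z'+X')/\sqrt2$ and $X_A=(Z'-X')/\sqrt2$. Then (R3) holds with error $b^2/2$.

The parallelogram law gives $\|(Z_A-\hat Z)\psi\|^2+\|(X_A-\hat X)\psi\|^2\le4b^2$. Hence
$$\|(Z_A-Z_B)\psi\|^2+\|(X_A-X_B)\psi\|^2\le9b^2.$$
Since $1-\Phi\le\frac12(1-Z_AZ_B)+\frac12(1-X_AX_B)$, the infidelity is at most $9b^2/4<26\varepsilon$ for $\varepsilon>0$, and zero for $\varepsilon=0$. ∎

**Proof of Proposition 3.** By Rao's concentration bound [Rao], there is $c>0$ such that, for large $n$, classical players win $G^n_{\omega-\nu}$ with probability at most $2^{-cn}$.

Playing the game with the given measurements is a two-outcome one-way LOCC measurement. It accepts $\rho$ with probability $\kappa$, and it accepts any separable state with some probability $q\le2^{-cn}$. The relative entropy between the two outcome distributions, in bits, is at least
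$$\kappa\log\frac\kappa q+(1-\kappa)\log(1-\kappa)\ge\kappa\Big(\frac{2cn}3-\log e\Big)\ge\frac{c\kappa n}2$$
for large $n$.

Data processing gives $E_F\ge E_R\ge c\kappa n/2$. Li and Winter [LW] proved that squashed entanglement is at least half the relative entropy to the separable states as measured by one-way LOCC. This gives the second bound. ∎

## References

- [AB] R. Arnon-Friedman, J.-D. Bancal. Device-independent certification of one-shot distillable entanglement. *New J. Phys.* 21, 2019.
- [AKT] A. Arqand, S. Kundu, E. Y.-Z. Tan. Flexible rigidity: compiling generic trusted-preparation protocols into sequential device-independent protocols. arXiv:2610.00444.
- [AY] R. Arnon-Friedman, H. Yuen. Noise-tolerant testing of high entanglement of formation. arXiv:1712.09368.
- [CN] M. Coudron, A. Natarajan. The parallel-repeated magic square game is rigid. arXiv:1609.06306.
- [Col] A. Coladangelo. Parallel self-testing of (tilted) EPR pairs via copies of (tilted) CHSH. arXiv:1609.03687.
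- [CRSV] R. Chao, B. Reichardt, C. Sutherland, T. Vidick. Overlapping qubits. *ITCS*, 2017.
- [DMTL] G. De Palma, M. Marvian, D. Trevisan, S. Lloyd. The quantum Wasserstein distance of order 1. *IEEE Trans. Inf. Theory* 67, 2021.
- [DW] I. Devetak, A. Winter. Distillation of secret key and entanglement from quantum states. *Proc. R. Soc. A* 461, 2005.
- [GSD] A. Gočanin, I. Šupić, B. Dakić. Sample-efficient device-independent quantum state verification and certification. *PRX Quantum* 3, 2022.
- [HHHH] R., P., M. and K. Horodecki. Quantum entanglement. *Rev. Mod. Phys.* 81, 2009.
- [HHHO] K., M. and P. Horodecki, J. Oppenheim. Secure key from bound entanglement. *Phys. Rev. Lett.* 94, 2005.
- [HJW] L. Hughston, R. Jozsa, W. Wootters. A complete classification of quantum ensembles having a given density matrix. *Phys. Lett. A* 183, 1993.
- [JMS] R. Jain, C. Miller, Y. Shi. Parallel device-independent quantum key distribution. *IEEE Trans. Inf. Theory* 66, 2020.
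- [JPY] R. Jain, A. Pereszlényi, P. Yao. A parallel repetition theorem for entangled two-player one-round games under product distributions. *CCC*, 2014.
- [KL] S. Kundu, O. Lalonde. Non-local games and communication complexity with noisy entanglement. arXiv:2609.05122.
- [Lie] E. Lieb. Convex trace functions and the Wigner–Yanase–Dyson conjecture. *Adv. Math.* 11, 1973.
- [LW] K. Li, A. Winter. Relative entropy and squashed entanglement. *Commun. Math. Phys.* 326, 2014.
- [McK] M. McKague. Self-testing in parallel with CHSH. arXiv:1609.09584.
- [MD] A. Marwah, F. Dupuis. Security proof for parallel DIQKD. arXiv:2507.03991.
- [NV] A. Natarajan, T. Vidick. A quantum linearity test for robustly verifying entanglement. *STOC*, 2017.
- [OAI] OpenAI. Threshold parallel repetition for finite-dimensional entangled games. Preprint, github.com/openai/math, 2026.
- [Rao] A. Rao. Parallel repetition in projection games and a concentration bound. *SIAM J. Comput.* 40, 2011.
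- [Raz] R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
- [RUV] B. Reichardt, F. Unger, U. Vazirani. Classical command of quantum systems. *Nature* 496, 2013.
- [VB] T. Vértesi, N. Brunner. Disproving the Peres conjecture by showing Bell nonlocality from bound entanglement. *Nat. Commun.* 5, 2014.
- [VWC] F. Verstraete, M. Wolf, J. I. Cirac. Quantum computation and quantum-state engineering driven by dissipation. *Nat. Phys.* 5, 2009.
- [Wil] M. Wilde. *Quantum Information Theory*. Cambridge University Press, 2013.
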